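\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{The Supercooled Stefan Problem.\\ Quasi-convexity and Singular Times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every space dimension, the free boundary of the supercooled Stefan problem is smooth outside a set of times of Hausdorff dimension zero. The same argument shows that the time derivative of a solution to the parabolic obstacle problem, with an arbitrary smooth obstacle and no monotonicity, is continuous outside such a set of times.
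\end{abstract}

\tableofcontents

\section{Introduction}

The supercooled Stefan problem describes the freezing of water kept below its freezing temperature. The amount of supercooling $\theta\geq0$ is caloric in the water, and the ice advances with normal speed $|\nabla\theta|$. Integrating $\theta$ from time $t$ up to the freezing time, one is led to a function $u$, with $u_t=-\theta$, such that
\begin{equation}\label{super}
\begin{cases}
\Delta u-u_t=\chi_{\{u>0\}},\quad u\geq0,\quad u_t\leq0,\\
u_t<0\quad\text{in }\{u>0\}
\end{cases}
\end{equation}
in an open subset of $\R^n\times\R$. This is a special case of the parabolic obstacle problem, which after subtraction of the obstacle reads
\begin{equation}\label{obst}
\begin{cases}
u\geq0,\quad \Delta u-u_t\leq f,\\
\Delta u-u_t=f\quad\text{in }\{u>0\}.
\end{cases}
\end{equation}
Freezing behaves very differently from melting, where $u_t\geq0$. Ice may nucleate, fronts may reach infinite speed, an open region may freeze in an instant, and the temperature may be discontinuous. We ask how often these things can happen.

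Engelstein, Kim and Mu\~noz \cite{EKM} proved that the free boundary of (\ref{super}) is the graph of a $C^1$ freezing time, whose critical points are the singular points. They also showed that jumps occur at a zero-dimensional set of times and that the rest of the singular set has parabolic dimension at most $n-1$. This gives smoothness at almost every time only for $n\leq2$. Sard's theorem is not available, since the freezing time need not be smooth: iterated logarithms appear already for $n=1$ (\cite{HV}). For melting, smoothness at almost every time was obtained by Figalli, Ros-Oton and Serra \cite{FRS} for $n\leq3$ and by Colombo \cite{Co} for $n=4$. For (\ref{obst}), Blanchet, Dolbeault and Monneau \cite{BDM} proved that $u_t$ is continuous at almost every time when $n=1$, allowing variable coefficients. To our knowledge, the question for (\ref{super}) was open for all $n\geq3$, and the question for (\ref{obst}) for all $n\geq2$.

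Here we answer both. In every dimension, \emph{the singular times of any solution of (\ref{super}) form a set of Hausdorff dimension zero} (\S\ref{sec:super}). For every smooth $f$, \emph{so do the times at which the time derivative of a solution of (\ref{obst}) has a discontinuity} (\S\ref{sec:time}).

We start from the idea of Athanasopoulos, Caffarelli and Milakis \cite{ACM}: in an obstacle problem, second derivatives obey a minimum principle in time as well as in space, so that the solution is quasi-convex. They deduced that $u_t^+$ is continuous. We use an interior space-time form of their estimate (\S\ref{sec:qc}) to study $u_t^-$. It prevents the supercooling from increasing near a singular point. For (\ref{super}) it also makes the freezing time semiconvex, so that below each singular point there is a paraboloid free of ice.

From this we deduce (\S\ref{sec:past}) that the free boundary in the past of a singular point is smooth at almost the parabolic scale, in a region much wider than a paraboloid. Passing from one scale to the next is then a smooth operation on the translates of $u$. We treat it (\S\ref{sec:charts}) by the reparametrization scheme which Yomdin \cite{Y} and Gromov \cite{G} devised for the entropy of smooth maps. It covers the singular points by few connected pieces, on each of which time is almost constant. Several other tools are adapted from \cite{FRS}, and are credited where they appear.

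\section{Quasi-convexity}\label{sec:qc}

We consider two problems in an open subset of $\R^{n+1}$. No initial or boundary condition is imposed, and solutions belong to $W^{2,1}_{p,\mathrm{loc}}$ for all $p<\infty$.

\medskip
\noindent\textit{\textbf{1st problem (Supercooled Stefan Problem):}} $u$ satisfies (\ref{super}).

\medskip
\noindent\textit{\textbf{2nd problem (Obstacle Problem):}} $u$ satisfies (\ref{obst}), where $f\in C^\infty$ has arbitrary sign.

\medskip
Until \S\ref{sec:super}, $u$ is any solution of the second problem. We write
$$H=\Delta-\partial_t,\quad \theta=-u_t,\quad \Omega=\{u>0\},\quad \Lambda=\{u=0\},\quad \Gamma=\partial\Omega .$$
The unit vector in the time direction is $e_t$, and $\|(x,t)\|=\max\{|x|,|t|^{1/2}\}$. We set $Q_r=B_r\times(-r^2,0]$, $Q_r^*=B_r\times(-r^2,r^2)$, $Q_r(q)=q+Q_r$, and
$$S(w,r)=\sup_{Q_r}|w|,\qquad u_q=u(q+\cdot),\qquad u_{q,r}(x,t)=r^{-2}u_q(rx,r^2t).$$
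When working near a point where $f>0$, we multiply $u$ by a constant so that $f=1$ at that point, and we stay in a neighborhood where $\frac12\leq f\leq2$.

The following facts are known (\cite{C77,KN,CPS}; see also \cite{B,LM,T} for variable $f$).
\begin{enumerate}
\item[(a)] $D^2u$ and $u_t$ are locally bounded. Where $f\geq\frac12$, $S(u_q,r)\geq c(n)r^2$ for $q\in\overline\Omega$.

\item[(b)] Let $p\in\Gamma$, $f(p)>0$ and $r\to0$. Either $u_{p,r}\to\frac12f(p)((x\cdot e)^+)^2$ for a unit vector $e$, and $p$ is called \emph{regular}, or $u_{p,r}$ converges in $\{t\leq0\}$ to a polynomial
\begin{equation}\label{poly}
P=\tfrac12Ax\cdot x-mt,\qquad A\geq0,\quad m\geq0,\quad \tr A+m=f(p),
\end{equation}
and $p$ is called \emph{singular}. The convergence is locally uniform.

\item[(c)] Locally in $\{f>0\}$ there are $\omega_0,\rho_0>0$ with the following property. Let $q\in\Gamma$, $\rho\leq\rho_0$, and suppose that after a rotation
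\begin{equation}\label{flat}
|u_{q,\rho}-\tfrac12f(q)(x_n^+)^2|\leq\omega_0\quad\text{in }Q_1^*.
\end{equation}
Then $\{u_{q,\rho}>0\}=\{x_n>g(x',t)\}$ in $Q^*_{1/2}$, with $|\nabla'g|\leq1$. The derivatives of every order of $g$, and of $u_{q,\rho}$ on this set, are bounded independently of $q$ and $\rho$.

\item[(d)] A solution in $\R^{n+1}$ with $f\equiv1$, bounded by $C(1+|x|^2+|t|)$ and singular at the origin, has the form (\ref{poly}) for $t\leq0$. Indeed, these polynomials have the largest Weiss energy \cite{W} among self-similar solutions, so the energy of such a solution is constant.
\end{enumerate}

For $q\in\Gamma$, let $\varrho(q)$ be the supremum of the radii $\rho\leq\rho_0$ for which (\ref{flat}) holds, with $\varrho(q)=0$ at singular points. By (c), the error in (\ref{flat}) at a scale $\rho<\varrho(q)$ is at most $C\rho/\varrho(q)$. Hence, along any sequence with $\tilde q\in\Gamma$, $q+\zeta\in\Gamma$ and $\zeta\to0$,
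\begin{equation}\label{transfer}
\left.\begin{aligned}
&\rho=o(\varrho(\tilde q)),\qquad \|\tilde q-q\|=o(\rho),\\
&|u_{q+\zeta}-u_q|=o(\rho^2)\ \text{ in }Q^*_\rho
\end{aligned}\right\}
\quad\Longrightarrow\quad \varrho(q+\zeta)\geq\rho\ \text{ eventually}.
\end{equation}

If $v_1,v_2$ solve (\ref{obst}) with right hand sides $f_1,f_2$, then $H(v_1-v_2)^+\geq-|f_1-f_2|$. Taking difference quotients gives $H(\partial_\zeta u)^\pm\geq-|\partial_\zeta f|$ for every $\zeta\in\R^{n+1}$. For $w\geq0$ with $Hw\geq-M$ we have the mean value inequality
\begin{equation}\label{mean}
\sup_{Q_{r/2}}w\leq C\Big(\fint_{Q_r}w^{1/2}\Big)^2+CMr^2 .
\end{equation}
Finally, let $\gamma$ be the standard Gaussian measure on $\R^n$, let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_\gamma$ refer to $L^2(\gamma)$, and let $\mathcal L=\Delta-y\cdot\nabla$. We put $w^r(y)=w(ry,-r^2/2)$ and denote $r\,d/dr$ by a dot, so that
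\begin{equation}\label{OU}
\dot w^r=-\mathcal Lw^r+r^2(Hw)^r .
\end{equation}

The next theorem is an interior version of the quasi-convexity theorem of \cite{ACM}. The weak $L^1$ estimate which takes the place of the boundary data was used for melting in \cite[\S3]{FRS}.

\begin{thm}\label{qc}
Locally, $u(q+\zeta)+u(q-\zeta)-2u(q)\geq-C|\zeta|^2$ for all small $\zeta\in\R^{n+1}$.
\end{thm}

\begin{proof}
In a small cylinder, let $M=\sup|f|$ and solve the penalized problem
$$Hu^\eta=f-Me^{-u^\eta/\eta},$$
with $u^\eta=u$ on the parabolic boundary. Zero is a subsolution, so $u^\eta\geq0$ and $|Hu^\eta|\leq2M$. Thus $u^\eta$ is smooth inside, is bounded in $W^{2,1}_{p,\mathrm{loc}}$, and tends to $u$ as $\eta\to0$. Let $|\zeta|=1$, $w=\partial_\zeta u^\eta$ and $b=M\eta^{-1}e^{-u^\eta/\eta}\geq0$. Then
$$Hw=f_\zeta+bw,\qquad Hw_\zeta\leq f_{\zeta\zeta}+bw_\zeta .$$
By Kato's inequality $H|w|\geq b|w|-C$. Integrating against a cutoff function, we find that $bw$, and hence $Hw$, is bounded in $L^1_{\mathrm{loc}}$. Therefore $\nabla w$ is locally bounded in $L^1$ and, by the Calder\'on--Zygmund estimate, $w_t$ is locally bounded in weak $L^1$. In particular $|w_\zeta|^{1/2}$ is bounded in $L^1_{\mathrm{loc}}$. Since $H(w_\zeta)^-\geq-C$, (\ref{mean}) bounds $(w_\zeta)^-$ independently of $\eta$.
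\end{proof}

For $p\in\Lambda$, let $m(p)$ be the number in (\ref{poly}) if $p$ is singular, and let $m(p)=0$ otherwise. This number controls $u_t$ in a full neighborhood of $p$.

\begin{lemma}\label{ut}
For every $p\in\Lambda$ we have, in the sense of essential limits,
$$0\leq\liminf_{q\to p}\theta(q)\leq\limsup_{q\to p}\theta(q)\leq m(p).$$
\end{lemma}

\begin{proof}
We may assume $p\in\Gamma$. The strong maximum principle excludes $f(p)<0$. In $\{t\leq0\}$ the functions $u_{p,r}$ converge to a limit $U$ with $U_t=-m(p)$, and their time derivatives converge locally in measure. If $f(p)>0$, this follows from (b), (c) and interior estimates. If $f(p)=0$, then $Hu_{p,r}\to0$ locally uniformly. Every limit is then nonnegative, caloric and zero at the origin, so $U=0$, and the convergence is strong in $W^{2,1}_p$.

Now apply (\ref{mean}) to $u_t^+$ in $Q_r(q)$, and let $q\to p$ and then $r\to0$. This gives the first inequality. By Theorem \ref{qc},
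$$\theta(q)\leq r^{-2}\big(u(q-r^2e_t)-u(q)\big)+Cr^2 ,$$
and the same two limits give the last one.
\end{proof}

We close the section with two comparison lemmas, both based on the quadratic barrier of \cite{C77}. In both, $\frac12\leq f\leq2$ and $T>0$ satisfies $T\|f_t\|_\infty\leq\frac14$.

\begin{lemma}\label{improve}
Let $c_0=1/(8n+5)$. If $q\in\Omega$ and $u\leq T\theta+c_0\rho^2$ a.e.\ in $Q_{2\rho}(q)$, then $u(q)\leq T\theta(q)$.
\end{lemma}

\begin{proof}
Take $q=0$. For small $h>0$ the function
$$u+T\,\frac{u-u(\cdot-he_t)}{h}-\frac{|x|^2-t}{8n+4}$$
is subcaloric in $\Omega\cap Q_\rho$. It is nonpositive on $\Lambda\cap Q_\rho$ and on the parabolic boundary of $Q_\rho$, hence also at the origin. Let $h\to0$.
\end{proof}

The inequality $u\leq T\theta$ allows an error in height to be traded for a delay in time.

\begin{lemma}\label{shift}
Let $\lambda=8(2n+1)T\delta\rho^{-2}$ and suppose that $u\leq T\theta$ a.e.\ in $Q_\rho(q)+[0,\lambda]e_t$. Let $v\geq0$ be continuous, with
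$$Hv\leq f+\delta\rho^{-2},\qquad v\geq u-\delta\qquad\text{in }\overline{Q_\rho(q)}.$$
If $v(q)=0$, then $u(q+\lambda e_t)=0$. If moreover $v=u(\cdot+\zeta)$, $q+\zeta\in\Gamma$, and $|v-u|\leq\delta\leq c\rho^2$ in $Q_\rho(q)$ with $c=c(n)$ small, then there is $\tilde q\in\Gamma$ with $\|\tilde q-q\|\leq C(\delta+\lambda)^{1/2}$.
\end{lemma}

\begin{proof}
Take $q=0$, $\mu=\lambda/T$ and $\tilde u=u(\cdot+\lambda e_t)$. Then $u\geq(1+\mu)\tilde u$ in $Q_\rho$. The function
$$F=v-(1+\mu)\tilde u+\frac{\mu(|x|^2-t)}{8(2n+1)}$$
is nonnegative where $\tilde u=0$ and on the parabolic boundary. Where $\tilde u>0$,
$$HF\leq\delta\rho^{-2}+\lambda\|f_t\|_\infty-\tfrac\mu2+\tfrac\mu8\leq0 .$$
So $F(0)\geq0$, which is the first claim. For the second, (a) applied to $v$ shows that $u>0$ somewhere in $Q_{C\sqrt\delta}$. The segment from that point to $\lambda e_t$ meets $\Gamma$.
\end{proof}

\section{A general implication on the set of singular times}\label{sec:general}

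In this section we isolate three properties of a singular point and show that points having them are rare in time. They are verified for our two problems in \S\ref{sec:further}.

\begin{defn}\label{cold}
A singular point, taken as the origin and with blow-up (\ref{poly}), is called \emph{cold} if
\begin{enumerate}
\item[(i)] $m>0$ or $\rank A\geq2$;
\item[(ii)] for some $K$, $u>0$ in $\{t<-K|x|^2\}$ near the origin;
\item[(iii)] for every $\eps>0$ and all sufficiently small $r$, $u\leq r^{2-\eps}\theta$ a.e.\ in $Q_r$.
\end{enumerate}
\end{defn}

\begin{thm}\label{general}
The time coordinates of the cold points form a set of Hausdorff dimension zero.
\end{thm}

Throughout the section the origin is a cold point, $f(0)=1$, and $P$ is the blow-up there.

\subsection{Estimates near the blow-up polynomial}

The first lemma says that, seen from any nearby free boundary point, $u$ resembles the same polynomial $P$ down to the scale at which the free boundary becomes flat.

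\begin{lemma}\label{exit}
Given $\omega>0$ there is $c>0$ such that, if $q\in\Gamma$, $\|q\|\leq c$, $0<\rho\leq c$ and $\varrho(q)\leq c\rho$, then $|u_q-P|\leq\omega\rho^2$ in $Q_\rho$.
\end{lemma}

\begin{proof}
Let $q_j\to0$, $\rho_j\to0$, $\varrho(q_j)/\rho_j\to0$, and let $U$ be a limit of $u_{q_j,\rho_j}$. We must show that $U=P$ for $t\leq0$. By (a) the origin is a free boundary point of $U$. It is not regular, since otherwise $\varrho(q_j)\geq c\rho_j$. By (d), $U=\frac12Bx\cdot x-m't$ for $t\leq0$. Lemma \ref{ut} gives $m'\leq m$, that is, $\tr B\geq\tr A$.

We next use a form of Caffarelli's monotonicity formula \cite{C93}. The inequality of Beckner, Kenig and Pipher (see \cite{CK}) states that, if $w_\pm\in H^1(\gamma)$ are nonzero and $w_+w_-=0$, then
$$\frac{\|\nabla w_+\|_\gamma^2}{\|w_+\|_\gamma^2}+\frac{\|\nabla w_-\|_\gamma^2}{\|w_-\|_\gamma^2}\geq2 .$$
Let $w_\pm$ be $(\partial_eu_{q_j})^\pm$ times a fixed spatial cutoff, and let $h_\pm(r)=\|w_\pm^r\|_\gamma^2$. Since $H(\partial_eu)^\pm\geq-C$ and $|w_\pm^r|\leq Cr(1+|y|)$, (\ref{OU}) gives $\dot h_\pm\geq2\|\nabla w_\pm^r\|_\gamma^2-Cr^3$. Hence $r^{-4}h_+h_-+Cr$ is nondecreasing, with $C$ independent of $j$.

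Compare its values at $\rho_j$ and at a fixed $r$. Letting $j\to\infty$ and then $r\to0$, we obtain $|Be|\leq|Ae|$ for every $e$. In an orthonormal eigenbasis of $A$ this gives $B_{ii}\leq|Be_i|\leq A_{ii}$. Since $\tr B\geq\tr A$, equality holds throughout, and $B=A$.
\end{proof}

The next two lemmas rest on a compactness remark. Suppose that $\sigma_j\to0$ and that the functions $w_j$ are locally uniformly bounded in a strip contained in $\{t<0\}$. Suppose also that $H(|w_j|-\sigma_j)^+\geq-\sigma_j$, and that $Hw_j\to0$ locally uniformly in $\{P>0\}$. Then a subsequence converges locally uniformly in $\{P>0\}$ to a caloric function $w$. By (i), the set $\{P=0,\,t<0\}$ is either empty or a cylinder over a subspace of codimension at least two. It is therefore removable, and $w$ is caloric in the whole strip. Applying (\ref{mean}) to truncations of $|w_j|$ in small cylinders gives
\begin{equation}\label{usc}
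|w_j|\leq|w|+o(1)\quad\text{locally uniformly in the strip}.
\end{equation}

\begin{lemma}\label{three}
Let $0<a\leq b<2$ with $1\notin[a,b]$. There are $\omega,C>0$, depending on $a,b,P$, with the following property. Let $w$ be continuous in $\overline{Q_R}$ with $H|w|\geq-M$, and let $|Hw|\leq M$ in $Q_\rho\cap\{P>\omega\rho^2\}$ for every $\rho\in[\rho_1,R]$. Then, for these $\rho$,
$$S(w,\rho)\leq C\Big[\Big(\frac\rho R\Big)^b\big(S(w,R)+MR^2\big)+\Big(\frac\rho{\rho_1}\Big)^aS(w,\rho_1)\Big].$$
\end{lemma}

\begin{proof}
Suppose this fails with $\omega=1/j$ and $C=j$. Let $\rho_*$ maximize the ratio of $S(w,\rho)$ to the bracket, and put $w_j(x,t)=w(\rho_*x,\rho_*^2t)/S(w,\rho_*)$. The ratio exceeds $j$, so
$$\rho_*/R\to0,\qquad M\rho_*^2/S(w,\rho_*)\to0,\qquad S(w_j,\rho_1/\rho_*)\to0 .$$
By maximality, $S(w_j,\xi)\leq\max\{\xi^a,\xi^b\}$ for $\rho_1/\rho_*\leq\xi\leq R/\rho_*$.

A limit of $w_j$ is caloric in $\{t<0\}$ with subquadratic growth, so it is an affine function of $x$. If $\rho_1/\rho_*\to0$, the growth bound holds for all $\xi>0$, and the limit vanishes because $1\notin[a,b]$. Otherwise the limit vanishes in a cylinder, hence everywhere. In both cases (\ref{mean}) contradicts $S(w_j,1)=1$.
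\end{proof}

Fix affinely independent points $a_0,\dots,a_n\in B_1$ with $P(a_i,-1)>0$. Values at these points suffice to control the affine part of an almost caloric function.

\begin{lemma}\label{contract}
There is $C_0$, depending only on $n$ and the $a_i$, such that for each $\kappa\in(0,\frac1{10})$ the following holds for all small $\sigma>0$. Suppose that in $B_{1/\sigma}\times(-1,-\kappa^2/2)$
$$|w|\leq(1+|x|)^3,\qquad H(|w|-\sigma)^+\geq-\sigma,\qquad |Hw|\leq\sigma\ \text{ in }\{P>\sigma\},$$
and that $|w(\kappa a_i,-\kappa^2)|\leq\kappa^2$ for all $i$. Then
$$|w|\leq C_0\kappa^2(1+|x|/\kappa)^3\quad\text{in }B_1\times[-2\kappa^2,-\kappa^2].$$
\end{lemma}

\begin{proof}
By compactness and (\ref{usc}), it suffices to treat a function $w$ which is caloric in $\R^n\times(-1,-\kappa^2/2)$. The heat kernel extends it up to $t=0$, with derivatives in $B_2\times[-\frac12,0]$ bounded by dimensional constants. So $|w-\ell|\leq C(|x|^2+|t|)$ there, for an affine function $\ell(x)$. Then $|\ell(\kappa a_i)|\leq C\kappa^2$, and hence $|\ell|\leq C\kappa^2(1+|x|/\kappa)$.
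\end{proof}

\subsection{Free boundary regularity in the past of a cold point}\label{sec:past}

We split space into the directions along which $u$ hardly varies and their orthogonal complement. In the complement the derivatives of $u$ are almost nondegenerate, and this forces the free boundary to be regular. The regularity is then carried along the other directions by Lemma \ref{shift}.

\begin{prop}\label{past}
Let $0<\eps\leq\frac1{100}$. For all small $r$, every $q=(x,-r^2)\in\Gamma$ with $|x|\leq r^{1-\eps}$ satisfies $\varrho(q)\geq r^{1+\eps}$.
\end{prop}

\begin{proof}
Let $N(e,r)=S(\partial_eu,r)$ and
$$Y=\{e\in\R^n:\ N(e,r)=O(r^{3/2})\text{ as }r\to0\},\qquad Z=Y^\perp .$$
Denote by $\Pi$ the orthogonal projection onto $Z$. Since $u_{0,r}\to P$, Lemma \ref{three} applies to $\partial_eu$ with any admissible $a,b$, any sufficiently small $R$, and any $\rho_1$.

\medskip
\textit{Step I: For each $\eta\in(0,\frac12)$ and all small $r$, $N(e,r)\geq r^{1+\eta}$ for all unit $e\in Z$.}

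Suppose $N(e_j,r_j)<r_j^{1+\eta}$ with $r_j\to0$ and $e_j\to e$. Lemma \ref{three}, with $a=1+\eta/2$, $b=3/2$, $\rho_1=r_j$ and $R$ fixed, gives
$$N(e_j,\rho)\leq C\rho^{3/2}+C\rho^ar_j^{\eta/2}.$$
In the limit the unit vector $e$ belongs to $Y\cap Z$, which is impossible.

\medskip
\textit{Step II: If $e_j\in Z$ are unit vectors and $r_j\to0$, then a subsequence of
$$w_j(x,t)=\partial_{e_j}u(r_jx,r_j^2t)/N(e_j,r_j)$$
converges in $\{P>0,\,t<0\}$ to $\nu\cdot x$, for some $\nu\in Z\setminus\{0\}$.}

Lemma \ref{three} with $a=b=3/2$ and $\rho_1=r_j$, together with Step I, gives $S(w_j,\xi)\leq C\xi^{3/2}$ for $1\leq\xi\leq c/r_j$. With $a=b=1/2$, $R=r_j$ and $\rho_1\to0$ it gives $S(w_j,\xi)\leq C\xi^{1/2}$ for $\xi\leq1$. So the limit is a linear function $\nu\cdot x$, and $\nu\neq0$ by (\ref{mean}).

Take a test function $\psi$ of integral one, supported in the interior of $Q_1$, and consider the symmetric matrices
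$$M_r=\int D^2u(rx,r^2t)\,\psi(x,t)\,dx\,dt .$$
Integration by parts gives
\begin{equation}\label{nu}
\nu=\lim_{j\to\infty}\frac{r_jM_{r_j}e_j}{N(e_j,r_j)},\qquad |M_ry|\leq Cr^{1/2}|y|\quad\text{for }y\in Y.
\end{equation}
By symmetry and Step I, $\nu\cdot y=0$ for $y\in Y$.

\medskip
\textit{Step III: Fix $C_1$ and $\eta\in(0,1)$. Every $q=(x,t)\in\Gamma$ close enough to the origin, with $t<0$ and $\|q\|\leq C_1|\Pi x|$, satisfies $\varrho(q)\geq|\Pi x|^{1+\eta}$.}

Suppose this fails along $q_j=(x_j,t_j)\to0$. Let $r_j=|\Pi x_j|$, and assume that $x_j/r_j\to\hat x$ and $t_j/r_j^2\to\hat t$. The map $\Pi M_{r_j}:Z\to Z$ either is onto or has a kernel. Hence there is a unit vector $e_j\in Z$ such that $\Pi M_{r_j}e_j$ is a multiple of $\Pi x_j$. By (\ref{nu}), the vector $\nu$ of Step II is a nonzero multiple of $\Pi\hat x$. Thus $\nu\cdot\hat x\neq0$.

On the other hand, Lemma \ref{exit} allows us to apply Lemma \ref{three} to $\partial_{e_j}u_{q_j}$ with $a=b=1/2$, $R=r_j$ and $\rho_1=r_j^{1+\eta/2}$. Since $|\nabla u_{q_j}|\leq C\rho_1$ in $Q_{\rho_1}$, for fixed $\xi\in(0,1)$ we obtain
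$$S(\partial_{e_j}u_{q_j},\xi r_j)\leq C\xi^{1/2}N(e_j,r_j)+Cr_j^{1+\eta/4}.$$
By Step I the last term is $o(N(e_j,r_j))$. Therefore $|\nu\cdot\hat x|\leq C\xi^{1/2}$ for every $\xi$, a contradiction.

\medskip
\textit{Step IV: Conclusion.}

Write $x=y+z$ with $y\in Y$, $z\in Z$, and let $R=r^{1-\eps}$. In $Q_{2R}$ we have
$$|u(\cdot+y)-u|\leq CR^{5/2},\qquad |f(\cdot+y)-f|\leq CR .$$
By (iii), Lemma \ref{shift} applies at $(z,-r^2)$ with $\rho=R$, $T=(3R)^{2-\eps}$ and $\delta=CR^{5/2}$. It yields $\tilde q=(\tilde x,\tilde t)\in\Gamma$ with $\|\tilde q-(z,-r^2)\|\leq r^{6/5}$.

By (ii), $K|\tilde x|^2\geq r^2/2$. Hence $|\Pi\tilde x|\geq cr$ and $\|\tilde q\|\leq C_1|\Pi\tilde x|$. Step III gives $\varrho(\tilde q)\geq cr^{1+\eps/2}$, and (\ref{transfer}) with $\rho=r^{1+\eps}$ completes the proof.
\end{proof}

\subsection{Parametrization of the cold points}\label{sec:charts}

We choose constants in the following order. Fix $0<\eps\leq\frac1{200}$, let $\beta=20\eps$, and fix an integer $k\geq1/\beta$. The number $\kappa$ will be small depending on these and on $P$. Next, $\sigma<\frac12\kappa^2\min_iP(a_i,-1)$ is as in Lemma \ref{contract}. Finally, $\omega\leq\sigma^3/2$ is as in Lemma \ref{three} for $a=b=2-\beta$.

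Apply Lemma \ref{exit} at the origin, and Proposition \ref{past} at each cold point. We see that the cold points in a neighborhood of the origin form a countable union of sets $E$ with the following property. There is $r_E>0$ such that, for all $p\in E$ and $r\leq r_E$,
\begin{enumerate}
\item[(E1)] $|u_p-P|\leq\omega r^2$ in $Q_r$;
\item[(E2)] $\varrho(q)\geq r^{1+2\eps}$ for every $q=p+(x,-r^2)\in\Gamma$ with $|x|\leq r^{1-2\eps}$;
\item[(E3)] $u\leq r^{2-\eps}\theta$ a.e.\ in $Q_r(p)$.
\end{enumerate}
Fix one such $E$. From now on $r$ is small depending on all of the above, and $L=r^{-\eps}$.

Let $I=(0,1)^{n+1}$. For a $C^k$ map $\varphi:I\to\R^{n+1}$ put
$$v^s=u_{\varphi(s),r},\qquad W_\alpha=\partial_s^\alpha v^s\ \text{ in }\{v^s>0\},$$
and extend $W_\alpha$ by zero. Multi-indices always satisfy $1\leq|\alpha|\leq k$.

\begin{defn}
The map $\varphi$ is an \emph{$(r,\delta)$-chart} if its image meets $E$ and, for all $s$ and $\alpha$,
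$$|\partial^\alpha\varphi|\leq r^{2\beta},\qquad |W_\alpha|\leq\delta(1+|x|)^3\quad\text{in }B_L\times[-2,-1].$$
\end{defn}

The bounds on $W_\alpha$ persist at later times with a dimensional constant. The reason is that the boundary values of $W_\alpha$ are at least quadratic in derivatives of lower order.

\begin{lemma}\label{propagate}
Let $\varphi$ be an $(r,\delta)$-chart with $\kappa r^\beta\leq\delta\leq r^\beta$. Then, for all $s,s'\in I$ and all $\alpha$,
\begin{align}
|v^s-v^{s'}|&\leq C_n\delta(1+|x|)^3&&\text{in }B_{L/2}\times[-2,0],\label{first}\\
|W_\alpha|&\leq C_n\delta(1+|x|)^3&&\text{in }B_{L/4}\times[-1,-\kappa^2/2],\label{higher}
\end{align}
where $C_n\geq1$ depends only on $n$. In the second cylinder the free boundary of $v^s$ is smooth, the boundary values of $|W_\alpha|$ on it are at most $\delta/L$, and $|HW_\alpha|\leq\delta/L$ in $\{v^s>0\}$.
\end{lemma}

\begin{proof}
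Note that $\delta\leq L^{-20}$. In $\{v^s>0\}$ the function $HW_\alpha$ is an $s$-derivative of a translate of $f$, so $|HW_\alpha|\leq Cr^{2\beta}\leq\delta/L$.

We shall use the maximum principle in the following form. Let $0\leq w\leq r^{-C}$ and $Hw\geq-\delta$ in $B_R\times(t_0,t_1)$, where $R\leq L$ and $-2\leq t_0<-1<t_1\leq0$. If $w\leq\delta(1+|x|)^3$ for $t\leq-1$, then for any fixed $c>0$
\begin{equation}\label{mp}
w\leq C(n)\delta(1+|x|)^3\quad\text{for }|x|\leq R-cL .
\end{equation}
Indeed, the lateral boundary contributes at most $r^{-C}e^{-c'L^2}\leq\delta$.

For $|\alpha|=1$, $W_\alpha$ is a directional derivative of $u$, so (\ref{mp}) applies to $|W_\alpha|$. Integration in $s$ gives (\ref{first}).

\medskip
\textit{Step I: Flatness at scale $\rho=L^{-3}$.}

Let $\varphi(s_0)\in E$. By (\ref{first}), $|v^s-v^{s_0}|\leq C\delta L^3\leq CL^{-17}$ in $B_{L/2}\times[-2,0]$. By (E3) at radius $rL$, $v^{s_0}\leq-L^3\partial_tv^{s_0}$ in $Q_L$. Apply Lemma \ref{shift}, in the rescaled variables and in cylinders of radius $1/2$. It shows that every free boundary point of $v^s$ in
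$$D=B_{L/2-1}\times[-7/4,-\kappa^2/4]$$
lies within parabolic distance $CL^{-7}$ of a free boundary point of $v^{s_0}$. By (E2), the rescaled radius $\varrho$ at the latter point is at least $c(\kappa)L^{-2}$. By (\ref{transfer}), the estimates of (c) hold for $v^s$ at scale $\rho$ around each of its free boundary points in $D$.

Choose cylinders
$$D\supset D_0\supset\dots\supset D_k\supset B_{L/4}\times[-3/2,-\kappa^2/2].$$
We arrange that consecutive radii differ by at least $c(k)L$, and that consecutive top and bottom times differ by at least $c(k,\kappa)$. By (c), interior estimates and the chain rule, $|W_\alpha|\leq r^{-C}$ in $D_0$.

\medskip
\textit{Step II: Boundary values.}

Near a free boundary point in $D_0$, extend $u$ smoothly from $\Omega$ and write the free boundary of $v^s$ as $x_n=g(s,x',t)$. On it, $v^s=\partial_nv^s=0$ and $\partial_{nn}v^s\geq c>0$.

Differentiate $\partial_nv^s(x',g,t)=0$ repeatedly in $s$. We find that $\partial_s^\mu g$, for $|\mu|\geq1$, is a polynomial without constant term in the quantities $\partial_n^jW_{\mu'}$ with $1\leq|\mu'|\leq|\mu|$. Its coefficients are polynomials in $1/\partial_{nn}v^s$ and the $\partial_n^jv^s$.

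Differentiating $v^s(x',g,t)=0$ once gives $W_\alpha(x',g,t)=0$ for $|\alpha|=1$. Differentiating this identity further, we find that for $|\alpha|\geq2$ the boundary value of $W_\alpha$ is a sum of products of \emph{at least two} factors $\partial_n^jW_\mu$ with $1\leq|\mu|<|\alpha|$. The coefficients are of the same kind as before. For instance,
$$\partial_{s_1}^2v^s=\frac{(\partial_n\partial_{s_1}v^s)^2}{\partial_{nn}v^s}\quad\text{on the free boundary},$$
whose sign is the one behind quasi-convexity.

\medskip
\textit{Step III: Induction on $|\alpha|$.}

We claim that, for $|\alpha|\leq j$, the bound in (\ref{higher}) holds in $D_j$, and that at the free boundary points in $D_j$
\begin{equation}\label{schauder}
\rho^{i+2l}|\nabla^i\partial_t^lW_\alpha|\leq C_{i,l}\,\delta L^3\qquad\text{for all }i,l\geq0 .
\end{equation}
Let $|\alpha|=j$ and assume the claim for lower orders. Rescale a cylinder of radius $\rho$ to unit size, dividing all functions by $\rho^2$. The factors of Step II and their derivatives are then $O(\delta L^9)$, and $\delta L^9\leq1$. Hence the boundary values of $W_\alpha$ in $D_{j-1}$, and their scaled tangential derivatives, are
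$$O\big(\rho^2(\delta L^9)^2\big)=O(\delta L^{-8}).$$
For $j=1$ they are zero.

It follows that $(|W_\alpha|-\delta/L)^+$ is continuous in $D_{j-1}$ and that (\ref{mp}) applies to it. This gives the bound in (\ref{higher}) in a cylinder halfway between $D_{j-1}$ and $D_j$. The boundary Schauder estimates at scale $\rho$ then give (\ref{schauder}) in $D_j$.
\end{proof}

The following is the basic step in the work of Yomdin and Gromov \cite{Y,G}.

\begin{lemma}\label{yomdin}
Let $G:I\to\R^{n+1}$ be of class $C^k$, with derivatives of order $k$ bounded by one, and let $B$ be a unit ball. Then $G^{-1}(B)$ is covered by the images of at most $C(n,k)$ maps $\psi:I\to I$ such that the derivatives of orders $1,\dots,k$ of $\psi$ and of $G\circ\psi$ are bounded by one.
\end{lemma}

\begin{proof}
We use the algebraic lemma (\cite{G}; a complete proof is in \cite{PW}). It states that a semialgebraic subset of a unit cube, of dimension at most $d$, is the union of the images of finitely many maps from $(0,1)^d$ with $C^k$ norm at most one. Their number depends only on $k$, the ambient dimension, and the number and degrees of the defining polynomials.

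We may assume that $B$ is centered at zero. A Taylor polynomial $G_0$ of degree $k-1$ satisfies $\|G-G_0\|_{C^k}\leq C$. Apply the algebraic lemma to the graph of $G_0$ over $\{s\in I:|G_0|\leq C+1\}$, and subdivide the cubes to reduce the constants to one.
\end{proof}

We can now pass from one scale to the next at a small cost.

\begin{prop}\label{refine}
Let $\varphi$ be an $(r,r^\beta)$-chart. Then $E\cap\varphi(I)$ is covered by the images of at most $\kappa^{-4\beta(n+1)}$ $(\kappa r,(\kappa r)^\beta)$-charts.
\end{prop}

\begin{proof}
Put $\delta=r^\beta$, $\delta'=\kappa^\beta\delta$ and $h=\kappa^{3\beta}$. The constants $C$ in this proof do not depend on $\kappa$. Cover $I$ by at most $(2/h)^{n+1}$ subcubes of side $h$ and reparametrize each by $I$. Here and below we discard maps whose image misses $E$. We obtain $(r,h\delta)$-charts. Let $\varphi'$ be one of them, let $v^s$ be its family, and set
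$$G(s)=\frac1{\kappa^2\delta'}\big(v^s(\kappa a_i,-\kappa^2)\big)_{i=0}^n .$$
By (E1) and (\ref{first}),
\begin{equation}\label{close}
|v^s-P|<\sigma\quad\text{in }B_{1/\sigma}\times[-2,0].
\end{equation}
So the points $(\kappa a_i,-\kappa^2)$ lie in $\{v^s>0\}$, and $G$ is of class $C^k$. By (\ref{higher}) for $\varphi$, the derivatives of $G$ of order $k$ are bounded by $Ch^k\kappa^{-2-\beta}\leq1$.

Suppose that $\varphi'(s),\varphi'(s')\in E$, and let $w=v^s-v^{s'}$. By (\ref{first}), $S(w,1)\leq Ch\delta$. By (E1), $S(w,\rho)\leq2\omega\rho^2$, and Lemma \ref{three} applies with $a=b=2-\beta$, $R=1$, $M=Cr^{2\beta}\leq h\delta$ and any $\rho_1$. Letting $\rho_1\to0$, we get
$$S(w,\kappa)\leq C\kappa^{2-\beta}h\delta=C\kappa^\beta\cdot\kappa^2\delta' .$$
Hence $G$ maps $(\varphi')^{-1}(E)$ into a unit ball.

Let $\psi$ be one of the maps of Lemma \ref{yomdin} and $\varphi''=\varphi'\circ\psi$. By the chain rule and $Ch\leq\kappa^{2\beta}$, $\varphi''$ is an $(r,\delta')$-chart with $|\partial^\alpha\varphi''|\leq(\kappa r)^{2\beta}$. The bound on $G\circ\psi$ says that its functions $W_\alpha$ satisfy
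$$|W_\alpha(\kappa a_i,-\kappa^2)|\leq\kappa^2\delta' .$$
By Lemma \ref{propagate} and (\ref{close}), Lemma \ref{contract} applies to $W_\alpha/(C_n\delta')$. Therefore
$$|W_\alpha|\leq C\delta'\kappa^2(1+|x|/\kappa)^3\quad\text{in }B_{L/4}\times[-2\kappa^2,-\kappa^2],$$
where for $|x|\geq1$ we have simply used (\ref{higher}).

After rescaling, this says that $\varphi''$ is a $(\kappa r,C\delta')$-chart. A last subdivision, into a number of cubes independent of $\kappa$, removes the constant. The total number of charts is at most $Ch^{-(n+1)}\leq\kappa^{-4\beta(n+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Fix a small $r_0$ and let $p\in E$. By (E2) and (c), the derivatives of $u$ in $\Omega$ are bounded near the compact set
$$p+\big\{|x|\leq r_0^{1-\eps},\ -2r_0^2\leq t\leq-r_0^2\big\}.$$
So a small enough cube centered at $p$ is the image of an affine $(r_0,r_0^\beta)$-chart. Countably many such cubes cover $E$. By Proposition \ref{refine}, for $r=\kappa^jr_0$ the part of $E$ in one cube is covered by at most $r^{-4\beta(n+1)}$ $(r,r^\beta)$-charts.

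Let $\varphi=(\varphi^x,\varphi^t)$ be one of them, with $\varphi(s_0)\in E$. At the point $(a_0,-1)$,
$$\big|r^{-1}\partial_i\varphi^x\cdot\nabla v^s+r^{-2}\partial_i\varphi^t\,\partial_tv^s\big|=|\partial_{s_i}v^s|\leq8r^\beta .$$
By (E1) and (\ref{first}), all the $v^s$ are positive in a fixed neighborhood of this point. Interior estimates give $|\nabla v^s|\leq C$ and $|\partial_tv^s-\partial_tv^{s_0}|\leq Cr^\beta$ there, while $|\partial_tv^{s_0}|\geq cr^\eps$ by (E3). Hence $|\partial_i\varphi^t|\leq Cr^{1-\eps}$, and $\varphi^t(I)$ is an interval of length at most $Cr^{1-\eps}$.

Thus the times of $E$ have Hausdorff dimension at most $80(n+1)\eps/(1-\eps)$. The same bound holds for the cold points in a neighborhood of any cold point and so, by a countable covering, for all cold points. Let $\eps\to0$.
\end{proof}

\section{Further implications on the two problems}\label{sec:further}

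\subsection{The supercooled Stefan problem}\label{sec:super}

In this subsection $u$ solves (\ref{super}). Our main result is the following.

\begin{thm}\label{main}
Let $n\geq1$ and let $u$ be a solution of (\ref{super}) in an open subset of $\R^n\times\R$. The set of times $t$ for which some $(x,t)$ is a singular point has Hausdorff dimension zero. At every other time, in particular at almost every time, the free boundary is a $C^\infty$ hypersurface of $\R^n$.
\end{thm}

We shall show that every singular point is cold. Quasi-convexity gives the paraboloid.

\begin{lemma}\label{freezing}
Let $0\in\Gamma$. Near the origin $\Lambda=\{t\geq\tau(x)\}$, where $\tau+K|x|^2$ is convex for some $K>0$. If the origin is singular, then $\tau\geq-K|x|^2$.
\end{lemma}

\begin{proof}
Fix a small $\rho$. On the compact set $\overline{Q^*_{4\rho}}\cap\{u\geq c_0\rho^2\}$ the function $\theta$ has a positive lower bound. So Lemma \ref{improve} gives $u\leq T\theta$ a.e.\ in $Q^*_{2\rho}$, for some $T$.

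Apply Lemma \ref{shift} to $v=u(\cdot+h)$, $h\in\R^n$, with $\delta=C|h|$. It shows that $u(x+h,t)=0$ implies $u(x,t+C|h|)=0$. Since $u_t\leq0$, near the origin $\Lambda$ is the epigraph of a Lipschitz function $\tau$ with $\tau(0)=0$.

Next define $q$ and $\zeta$ by $q\pm\zeta=(x\pm h,\tau(x\pm h))$, so that $|\zeta|\leq C|h|$, and let
$$v=\tfrac12\big(u(\cdot+\zeta)+u(\cdot-\zeta)\big).$$
Then $Hv\leq1$ and $v(q)=0$. By Theorem \ref{qc}, $v\geq u-C|h|^2$. Lemma \ref{shift} now gives
$$\tau(x)\leq\tfrac12\big(\tau(x+h)+\tau(x-h)\big)+K|h|^2,$$
which is the asserted convexity.

If $\tau+K|x|^2$ is negative somewhere, then by convexity $\tau\leq-c|x|$ near the origin in an open cone. The blow-up of $u$ then vanishes on that cone at all times, so it is not of the form (\ref{poly}).
\end{proof}

For a bounded smooth domain $O\subset\R^n$, let $\lambda(O)$ be the first Dirichlet eigenvalue of $-\mathcal L$. A self-similar region free of ice yields a lower bound for the supercooling.

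\begin{lemma}\label{lower}
Suppose that $u^r>0$ in $\overline O$ for all small $r$. Then on each compact subset of $O$ we have $\theta^r\geq cr^{\lambda(O)}$ for all small $r$.
\end{lemma}

\begin{proof}
Let $\phi>0$ be the first eigenfunction and $r=\sqrt{-2t}$. By (\ref{OU}), $r^{\lambda(O)}\phi(x/r)$ is caloric in $\{x/r\in O\}$, and it vanishes on the lateral boundary. At a fixed initial time a small multiple of it lies below $\theta$. The maximum principle gives the claim.
\end{proof}

We now exclude the one blow-up whose zero set is not removable. The frequency computation and the orthogonality relation below come from \cite{FRS}; compare also \cite{EKM}. Testing against a solution of one variable is the device of Franceschini and Savin \cite{FS} for the thin obstacle problem.

\begin{lemma}\label{rankone}
No singular point of (\ref{super}) has $m=0$ and $\rank A=1$.
\end{lemma}

\begin{proof}
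Suppose that the blow-up at the origin is $P=\frac12x_n^2$. We write $\mathcal E$ for terms which are $O(e^{-c/r^2})$.

\medskip
\textit{Step I: Monotonicity.}

Let $P'$ be any polynomial of the form (\ref{poly}), and let $w$ be $u-P'$ times a fixed spatial cutoff equal to one near the origin. With $\chi=\chi_\Lambda$, restricted to the support of the cutoff, set
$$h=\|w^r\|_\gamma^2,\qquad D=\|\nabla w^r\|_\gamma^2,\qquad J=r^2\langle\chi^r,(P')^r\rangle\geq0 .$$
Near the origin $Hw=-\chi$. Moreover $w=-P'$ and $\dot w^r=-2(P')^r$ a.e.\ on $\Lambda$. By (\ref{OU}),
\begin{equation}\label{ident}
\tfrac12\dot h=\langle\dot w^r,w^r\rangle=D+J+\mathcal E,\qquad \dot D=2\|\dot w^r\|_\gamma^2-4J+\mathcal E .
\end{equation}
It follows that
$$r\frac d{dr}\,\frac{D-2h}{r^4}=2r^{-4}\|\dot w^r-2w^r\|_\gamma^2+\mathcal E .$$
Also $r^{-4}(D-2h)\to0$, because $P-P'$ is caloric and homogeneous of degree two. Hence $D\geq2h+\mathcal E$, and $r^{-4}h$ is nondecreasing up to $\mathcal E$.

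From now on $w,h,D,J$ refer to $P'=P$. For a general $P'$, the monotonicity just proved reads
\begin{equation}\label{monneau}
\|r^{-2}w^r+(P-P')^1\|_\gamma^2\geq\|(P-P')^1\|_\gamma^2+\mathcal E .
\end{equation}

\medskip
\textit{Step II: The frequency lies in $[2,3)$.}

The quadratic form $\int(|\nabla\phi|^2-\phi^2)\,d\gamma$ vanishes at $\phi=|y_n|$. It becomes negative when a small positive bump at the origin is added. Hence there is $O$ with $\lambda(O)<1$ and
$$\overline O\subset\{y_n\neq0\}\cup\{|y|^2<1/(2K)\}.$$
By Lemma \ref{freezing} and the convergence to $P$, Lemma \ref{lower} applies to $O$. Integrate $w_t=-\theta$ between the times $-r^2/2$ and $-(\xi r)^2/2$, with $\xi<1$ fixed close to one. This gives $h(r)+h(\xi r)\geq cr^{4+2\lambda(O)}$. By Step I,
\begin{equation}\label{hlow}
h(r)\geq cr^{4+2\lambda(O)} .
\end{equation}
In particular the errors $\mathcal E$ may be divided by powers of $h$.

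For $N=D/h$, (\ref{ident}) and $D\geq2h+\mathcal E$ give
$$\dot N\geq\frac{2\big(\|\dot w^r\|_\gamma^2h-\langle\dot w^r,w^r\rangle^2\big)+2J^2}{h^2}+\mathcal E=\frac{2\|\dot w^r-Nw^r\|_\gamma^2}{h}+\mathcal E .$$
So $\lambda=N(0^+)\geq2$ exists. Since $\dot h\geq2Nh+\mathcal E$, we have $h\leq Cr^{2\lambda}$, and (\ref{hlow}) gives $\lambda<3$.

\medskip
\textit{Step III: The second blow-up is a quadratic polynomial.}

By the inequality for $\dot N$, there are $r_j\to0$ along which $\|\dot w^r-Nw^r\|_\gamma^2/h\to0$. The embedding of $H^1(\gamma)$ in $L^2(\gamma)$ is compact. So a subsequence of $w^{r_j}/h(r_j)^{1/2}$ converges weakly in $H^1(\gamma)$ to some $V$ with $\|V\|_\gamma=1$. The trace of $V$ on $\{y_n=0\}$ is nonnegative, since $u\geq0$. By (\ref{OU}), the functional
$$\nu(\phi)=\int(\nabla V\cdot\nabla\phi-\lambda V\phi)\,d\gamma=\lim_{j\to\infty}\frac{r_j^2\langle\chi^{r_j},\phi\rangle}{h(r_j)^{1/2}}$$
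is nonnegative on nonnegative $\phi\in H^1(\gamma)$. It vanishes when $\phi$ has compact support in $\{y_n\neq0\}$, and hence whenever $\phi$ has zero trace.

Let $\Phi$ be the Hermite function which solves $\Phi''-y\Phi'+\lambda\Phi=0$ and behaves like $y^\lambda$ as $y\to+\infty$. In terms of the Gamma function, and since $2\leq\lambda<3$,
$$\Phi(0)=\frac{2^{\lambda/2}\sqrt\pi}{\Gamma(\frac{1-\lambda}2)}<0,\qquad \Phi'(0)=-\frac{2^{(\lambda+1)/2}\sqrt\pi}{\Gamma(-\frac\lambda2)}\leq0 .$$
Integrating by parts in the two half spaces, we find
$$0\geq\Phi(0)\nu(1)=\nu\big(\Phi(|y_n|)\big)=-\frac{2\Phi'(0)}{(2\pi)^{n/2}}\int_{\{y_n=0\}}Ve^{-|y'|^2/2}\,dy'\geq0 .$$
Thus $\nu(1)=0$, so $\nu=0$ and $V$ is an eigenfunction of $-\mathcal L$. It follows that $\lambda=2$ and $V=\frac12(By\cdot y-\tr B)$, with $B\neq0$ symmetric.

\medskip
\textit{Step IV: Contradiction.}

Since $V\geq0$ on $\{y_n=0\}$, the tangential block of $B$ is nonnegative and $\tr B\leq0$. Expand (\ref{monneau}) and divide by $r_j^{-2}h(r_j)^{1/2}$, which tends to zero. We get $\langle V,(P-P')^1\rangle\geq0$, that is,
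$$B_{nn}\geq\tr(BA')\qquad\text{for all }A'\geq0\text{ with }\tr A'\leq1 .$$
The choice $A'=0$ gives $B_{nn}\geq0$, and so $B_{nn}=\tr B=0$. The choices $A'=e\otimes e$ then give $B\leq0$. Hence $B=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let the origin be singular. Lemmas \ref{rankone} and \ref{freezing} give (i) and (ii) of Definition \ref{cold}. For (iii) we claim that, for all small $r$,
\begin{equation}\label{thetalow}
\theta\geq r^{\eps/2}\quad\text{in }Q_{3r}\cap\{u\geq c_0r^2\}.
\end{equation}
If $m>0$, interior estimates give $\theta\geq m/2$ on this set.

If $m=0$, then $\ker A$ has codimension at least two, so it has zero capacity and connected complement. Choose $O$ compactly contained in this complement, with $\lambda(O)<\eps/4$. By Lemma \ref{lower} at radius $10r$, $\theta\geq cr^{\eps/4}$ on a ball of radius $cr$ at time $-50r^2$. The set in (\ref{thetalow}) stays at distance at least $cr$ from $\ker A$. Harnack's inequality, applied outside a thin neighborhood of $\ker A$, proves (\ref{thetalow}).

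Since $\theta\geq0$ and $u\leq Cr^2$ in $Q_{3r}$, it follows that $u\leq r^{2-\eps}\theta+c_0r^2$ there. Lemma \ref{improve} gives (iii). So every singular point is cold, and the result follows from Theorem \ref{general} and (c).
\end{proof}

\subsection{Continuity of the time derivative for a general obstacle}\label{sec:time}

We return to the second problem, with no sign condition on $f$ or on $u_t$. Here the free boundary may be singular at all times, as stationary solutions show. However, a solution is automatically supercooled just before each jump of its time derivative. This yields the following complement to the continuity of $u_t^+$ proved in \cite{ACM}.

\begin{thm}\label{time}
Let $n\geq1$, $f\in C^\infty$, and let $u$ be a solution of (\ref{obst}). There is a set $\mathcal T\subset\R$ of Hausdorff dimension zero such that, at every point $(x,t)$ with $t\notin\mathcal T$, the function $u$ is differentiable and $u_t$ is continuous in space and time.
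\end{thm}

\begin{proof}
The solution is smooth in $\Omega$, and $\nabla u$ is continuous by (a). At a point $p\in\Lambda$ with $m(p)=0$, Lemma \ref{ut} shows that $u_t\to0$. Since $u$ is Lipschitz, it is differentiable at such a point. By Theorem \ref{general}, it remains to check that a point with $m=m(p)>0$ is cold.

Take $p=0$ and $f(0)=1$. Condition (i) is clear, and (ii) follows from $u=P+o(|x|^2+|t|)$. Let $u\leq C_1r^2$ in $Q_{3r}$, and set $T=2C_1r^2/m$. For small $r$, interior estimates give $\theta\geq m/2$ on $Q_{3r}\cap\{u\geq c_0r^2/2\}$. On the rest of $Q_{3r}$, Lemma \ref{ut} gives $\theta\geq-o(1)$. Hence
$$u\leq T\theta+c_0r^2\quad\text{a.e.\ in }Q_{3r}.$$
By Lemma \ref{improve}, $u\leq T\theta$ a.e.\ in $Q_r$, which implies (iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACM} I.~Athanasopoulos, L.~Caffarelli, and E.~Milakis. Parabolic obstacle problems, quasi-convexity and regularity. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 19:781--825, 2019.

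\bibitem{B} A.~Blanchet. On the singular set of the parabolic obstacle problem. \emph{J. Differential Equations}, 231:656--672, 2006.

\bibitem{BDM} A.~Blanchet, J.~Dolbeault, and R.~Monneau. On the continuity of the time derivative of the solution to the parabolic obstacle problem with variable coefficients. \emph{J. Math. Pures Appl.}, 85:371--414, 2006.

\bibitem{C77} L.~Caffarelli. The regularity of free boundaries in higher dimensions. \emph{Acta Math.}, 139:155--184, 1977.

\bibitem{C93} L.~Caffarelli. A monotonicity formula for heat functions in disjoint domains. In \emph{Boundary value problems for partial differential equations and applications}, pages 53--60. Masson, Paris, 1993.

\bibitem{CK} L.~Caffarelli and C.~Kenig. Gradient estimates for variable coefficient parabolic equations and singular perturbation problems. \emph{Amer. J. Math.}, 120:391--439, 1998.

\bibitem{CPS} L.~Caffarelli, A.~Petrosyan, and H.~Shahgholian. Regularity of a free boundary in parabolic potential theory. \emph{J. Amer. Math. Soc.}, 17:827--869, 2004.

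\bibitem{Co} G.~Colombo. Generic regularity in time for solutions of the Stefan problem in $4+1$ dimensions. arXiv:2504.11876, 2025.

\bibitem{EKM} M.~Engelstein, I.~Kim, and S.~Mu\~noz. Regularity of the free boundary for the supercooled Stefan problem in arbitrary dimensions. arXiv:2512.10136, 2025.

\bibitem{FRS} A.~Figalli, X.~Ros-Oton, and J.~Serra. The singular set in the Stefan problem. \emph{J. Amer. Math. Soc.}, 37:305--389, 2024.

\bibitem{FS} F.~Franceschini and O.~Savin. Solutions to the thin obstacle problem and the 2D frequency. Preprint.

\bibitem{G} M.~Gromov. Entropy, homology and semialgebraic geometry. \emph{Ast\'erisque}, 145--146:225--240, 1987.

\bibitem{HV} M.~A. Herrero and J.~J.~L. Vel\'azquez. Singularity formation in the one-dimensional supercooled Stefan problem. \emph{European J. Appl. Math.}, 7:119--150, 1996.

\bibitem{KN} D.~Kinderlehrer and L.~Nirenberg. Regularity in free boundary problems. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 4:373--391, 1977.

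\bibitem{LM} E.~Lindgren and R.~Monneau. Pointwise regularity of the free boundary for the parabolic obstacle problem. \emph{Calc. Var. Partial Differential Equations}, 54:299--347, 2015.

\bibitem{PW} J.~Pila and A.~J. Wilkie. The rational points of a definable set. \emph{Duke Math. J.}, 133:591--616, 2006.

\bibitem{T} C.~Torres-Latorre. Parabolic boundary Harnack inequalities with right-hand side. \emph{Arch. Ration. Mech. Anal.}, 248, 2024.

\bibitem{W} G.~S. Weiss. Self-similar blow-up and Hausdorff dimension estimates for a class of parabolic free boundary problems. \emph{SIAM J. Math. Anal.}, 30:623--644, 1999.

\bibitem{Y} Y.~Yomdin. Volume growth and entropy. \emph{Israel J. Math.}, 57:285--300, 1987.

\end{thebibliography}

\end{document}
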